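\documentclass{article}
\usepackage[a4paper, margin=1.25in]{geometry}
\usepackage{amsfonts,amssymb,amsthm,mathtools,enumitem}
\usepackage{algorithm,algpseudocode}
\usepackage{hyperref}

\DeclareMathOperator{\tr}{tr}
\DeclarePairedDelimiter{\norm}{\lVert}{\rVert}
\DeclarePairedDelimiter{\abs}{\lvert}{\rvert}
\newcommand{\M}{\mathbb{M}}
\newcommand{\Sy}{\mathbb{S}}
\newcommand{\I}{\mathbb{I}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\ED}{E_{\mathrm{D}}}
\newcommand{\wc}{{\,\cdot\,}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exmp}[thm]{Example}

\begin{document}

\title{The PPT Distillable Entanglement:\\ Single-Copy Formula, Strong Converse and Computability}
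\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The relative entropy of entanglement over states with positive partial transpose (PPT) is a tractable upper bound on the rate at which PPT operations can distill entanglement. The rate itself, introduced by Rains, is defined by a limit of semidefinite programs of exponentially growing size. In this paper, we remove this limit for every bipartite state. We show that the PPT distillable entanglement is determined by an infinite-dimensional linear program posed on a single copy of the system. Its variable is a plurisubharmonic function of a matrix which satisfies a Cauchy--Schwarz inequality. Below this rate the optimal fidelity tends to one exponentially fast. Above it the fidelity tends to zero exponentially fast, and we identify the exact exponent. It follows that PPT distillation has the strong converse property, that its rate is a continuous function of the state, and that this rate can be computed to any prescribed accuracy.
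\end{abstract}

\section{Introduction}

The distillable entanglement of a bipartite state is the largest rate at which maximally entangled pairs can be extracted from many copies of it. Local operations and classical communication are hard to optimize over, so Rains~\cite{rains1999,rains2001} proposed to allow all PPT operations. He showed that the best fidelity obtainable from $n$ copies is then the value of a semidefinite program. The asymptotic rate is a threshold for the behaviour of these programs as $n\to\infty$, and solving finitely many of them does not locate this threshold. In practice one therefore computes entropic upper bounds. For example, He, Saunderson and Fawzi~\cite{he2023} give a Bregman proximal method with convergence guarantees for the relative entropy of entanglement over PPT states. The goal of this work is to characterize and compute the operational rate itself. There are two obstacles.

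First, the variable of Rains's program is subject to three constraints: it is positive semidefinite, its norm is bounded, and the norm of its partial transpose is bounded. A permutation-invariant operator on $n$ copies is the same thing as a homogeneous polynomial of degree $n$ in one matrix variable. Up to polynomial factors, the two norm constraints are pointwise bounds on this polynomial. Positivity is not a pointwise condition. It does imply a pointwise Cauchy--Schwarz inequality, and we show that on the exponential scale nothing more is needed.

Second, an analysis on the exponential scale cannot distinguish a fidelity of $e^{-\sqrt n}$ from a fidelity close to one. To determine the rate we must also prove a strong converse, and for this the norm constraint has to be met exactly. We overcome both obstacles with one construction. It takes a positive operator which satisfies the required bounds when tested on density matrices, and perturbs it so that it satisfies them on all complex matrices.

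\subsection{Related Work}

Rains~\cite{rains2001} bounded the PPT distillable entanglement from above by a relative entropy, now called the Rains bound, and showed that it is attained for maximally correlated states. The hashing inequality~\cite{devetak2005} gives a lower bound. Fang, Fawzi and Fawzi~\cite{fang2025} showed how to approximate regularized relative entropies such as the regularized Rains bound. Ao, Philip and Streltsov~\cite{ao2026} proved that the regularized PPT relative entropy is additive. These regularized quantities are again upper bounds on the rate. We refer to Lami~\cite{lami2026} for recent work on PPT distillation and the regularized Rains bound, and to Zhu and Wang~\cite{zhu2026} for zero-error distillation. For the reverse task of preparing a state with zero error, Lami, Mele and Regula~\cite{lami2024} found an efficient algorithm, and Mele, Sen and Lami~\cite{mele2026} a single-letter formula. To our knowledge, no unregularized formula, strong converse or approximation algorithm was known for the PPT distillable entanglement of a general state.

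Our techniques have several sources. Matrix functions satisfying a Cauchy--Schwarz inequality were introduced by Lieb~\cite{lieb1976}. Catlin and D'Angelo~\cite{catlin1999} showed that a strict inequality of this type makes high powers of a Hermitian polynomial positive. Bergweiler and Eremenko~\cite{bergweiler2015} characterized the limiting potentials of univariate polynomials with positive coefficients by subharmonicity and a pointwise inequality. Our formula for the exponent rests on a matrix analogue of their result. We also use the postselection technique~\cite{christandl2009}, a gluing argument in the style of Richberg~\cite{richberg1968}, and the cutoff method of H\"ormander and Wermer~\cite{hormander1968} for approximation near totally real sets. The argument for extending homogeneous polynomials from a subvariety is known from arithmetic geometry~\cite{bost2004}. Proposition~\ref{prop:test} plays a role similar to that of blurring in work on the generalized quantum Stein's lemma~\cite{lami2025,grinko2026}.

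\subsection{Main Results}

We introduce a convex cone $\LL$ of functions of a single-copy matrix, which we call Lieb gauges. We prove that the PPT distillable entanglement $\ED(\rho)$ of any state $\rho$ satisfies
\begin{equation}\label{eqn:main}
e^{-\ED(\rho)}=\min\bigl\{t : f\in\LL,\ f(\rho)=1,\ f(Y)\le\norm{Y}_1\text{ and }f(Y)\le t\norm{Y^\Gamma}_1\text{ for all }Y\bigr\},
\end{equation}
where $\Gamma$ is the partial transpose. The same cone gives the exact exponential rate at which the fidelity decays above $\ED(\rho)$, and this rate is always positive. These results are stated in Theorem~\ref{thm:main}.

Next, we discretize the formula into finite linear programs. Together with the hashing inequality, these give an algorithm which computes $\ED(\rho)$ to any accuracy (Theorem~\ref{thm:alg}). We also deduce that $\ED$ is continuous on the whole state space (Corollary~\ref{cor:cont}). We prove that the algorithm terminates, but we do not bound its running time.

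\section{Preliminaries}

\subsection{Notation}

Let $\mathcal H=\mathcal H_A\otimes\mathcal H_B$ have dimension $d\ge2$. Let $\M$ be the space of complex $d\times d$ matrices with inner product $\langle a,b\rangle=\tr[a^\dag b]$, and let $\D\subset\M$ be the set of density matrices, which we also call states. We write $\norm{\wc}_p$ for the Schatten norms, $\preceq$ for the semidefinite order, and $\abs Y=(Y^\dag Y)^{1/2}$. Logarithms are natural. The partial transpose $Y^\Gamma$ on $\mathcal H_B$ preserves the trace and the Frobenius norm, so
\begin{equation}\label{eqn:gamma}
\abs{\tr Y}\le\norm{Y^\Gamma}_1\le d\norm Y_1\quad\text{and}\quad\norm Y_1\le d\norm{Y^\Gamma}_1 .
\end{equation}
We write
\[
Y\lhd(P,Q)\quad\text{if}\quad\begin{pmatrix}P&Y\\Y^\dag&Q\end{pmatrix}\succeq0 .
\]
For example, $ab^\dag\lhd(aa^\dag,bb^\dag)$, $Y\lhd(\abs{Y^\dag},\abs Y)$, and $Y\lhd(P,Y^\dag P^{-1}Y)$ for $P\succ0$. A channel $\NN:\M\to\M$ is \emph{strictly positive} if $\NN(X)\succ0$ for all $X\in\D$.

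Let $\Sy_n$ be the algebra of permutation-invariant operators on $\mathcal H^{\otimes n}$. The \emph{symbol} of an operator $W$ on $\mathcal H^{\otimes n}$ is
\[
p_W(Y)\coloneqq\tr[WY^{\otimes n}].
\]
This identifies $\Sy_n$ with the homogeneous polynomials of degree $n$ on $\M$, and $p_{W^\Gamma}(Y)=p_W(Y^\Gamma)$. We call a homogeneous polynomial Hermitian, positive or positive definite if the corresponding element of $\Sy_n$ is Hermitian, positive semidefinite or positive definite. We use $\preceq$ for polynomials in the same way. The product of two symbols is the symbol of the symmetrized tensor product. Hence all three properties are preserved by products, and also by composition with a channel.

\begin{lem}\label{lem:symbol}
Let $W\in\Sy_n$ and $\kappa_n\coloneqq(n+1)^{d^2}$. Then $\dim\Sy_n\le\kappa_n$, and:
\begin{enumerate}[label=(\alph*)]
\item $W\succeq0$ if and only if $(a,b)\mapsto p_W(ab^\dag)$ is a positive semidefinite kernel on $\M$;
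\item $\norm W_\infty\le\kappa_n^2\max\{\abs{p_W(Y)}:\norm Y_1\le1\}$;
\item $\norm W_2\le\kappa_n\max\{\abs{p_W(Y)}:\norm Y_2\le1\}$;
\item $\norm W_1\le\kappa_n\max\{\abs{p_W(U)}:U\text{ unitary}\}$.
\end{enumerate}
\end{lem}
\begin{proof}
See Appendix~\ref{appdx:symbol}.
\end{proof}

\subsection{PPT Distillation}

A PPT operation is a bipartite channel which remains completely positive when conjugated by the partial transpose. By~\cite[Theorem 3.1]{rains2001}, the largest fidelity with a maximally entangled state of Schmidt rank $K$ that a PPT operation can obtain from $\rho$ is
\begin{equation}\label{eqn:rains}
F(\rho;K)\coloneqq\max\bigl\{\tr[W\rho]:0\preceq W\preceq\I,\ \norm{W^\Gamma}_\infty\le1/K\bigr\}.
\end{equation}
We use this expression for all real $K\ge1$, and set $F_n(\rho,r)\coloneqq F(\rho^{\otimes n};e^{nr})$. The \emph{PPT distillable entanglement} is
\[
\ED(\rho)\coloneqq\sup\{r\ge0:F_n(\rho,r)\to1\text{ as }n\to\infty\}.
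\]
Tensor products of feasible operators are feasible. Hence $F_n(\rho,r)$ is supermultiplicative in $n$, and $F_n(\rho,r)^{1/n}$ converges to its supremum.

\subsection{Plurisubharmonic Functions}

An upper semicontinuous function $u:\mathbb C^k\to[-\infty,\infty)$ is \emph{plurisubharmonic} (psh) if
\[
u(y)\le\frac1{2\pi}\int_0^{2\pi}u(y+e^{i\theta}z)\,d\theta\quad\text{for all }y,z\in\mathbb C^k .
\]
This is a local property. Convex functions are psh, as is $\log\abs p$ for holomorphic $p$. The class is closed under sums, maxima, and composition with holomorphic maps. A convex nondecreasing function of a psh function is psh, and so is any supremum of psh functions which is continuous. We call $f\ge0$ \emph{homogeneous} if $f(\lambda y)=\abs\lambda f(y)$ for all $\lambda\in\mathbb C$. A homogeneous $f$ is psh if and only if $\log f$ is psh. See~\cite{klimek1991} for these facts. We need three classical theorems.

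\begin{prop}[{Siciak; see~\cite[Theorem 5.1.6]{klimek1991}}]\label{prop:siciak}
Let $h$ be continuous, homogeneous and psh on $\mathbb C^k$, and positive away from the origin. Then $h$ is the pointwise supremum of the functions $\abs q^{1/\deg q}$, where $q$ ranges over homogeneous polynomials with $\abs q^{1/\deg q}\le h$.
\end{prop}

\begin{prop}[{H\"ormander~\cite[Theorem 4.4.2]{hormander1990}}]\label{prop:hormander}
Let $\psi$ be continuous and psh on $\mathbb C^k$, and let $\omega$ be a smooth, compactly supported, $\bar\partial$-closed $(0,1)$-form. Then there is a function $s$ with $\bar\partial s=\omega$ and
\[
\int\abs s^2e^{-\psi}(1+\abs y^2)^{-2}\,dy\le\int\abs\omega^2e^{-\psi}\,dy .
\]
\end{prop}

\begin{prop}[{Cartan; see~\cite[Sections V.B and VIII.A]{gunning1965}}]\label{prop:cartan}
Let $\mathcal V$ be a closed analytic subvariety of a convex open set $\Omega\subseteq\mathbb C^k$, and let $\Omega'\subset\Omega$ be compact. There is a constant $C$ such that every holomorphic function on $\mathcal V$ which is bounded by $1$ has a holomorphic extension to $\Omega$ which is bounded by $C$ on $\Omega'$.
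\end{prop}

The existence of an extension in Proposition~\ref{prop:cartan} follows from Cartan's Theorem B. The uniform constant comes from the open mapping theorem, applied to the restriction map between the Fr\'echet spaces of holomorphic functions on $\Omega$ and on $\mathcal V$.

\section{Lieb Gauges}

If $W$ is feasible for $F_n(\rho,r)$, then $\abs{p_W}^{1/n}$ is a function on $\M$, whatever the value of $n$. The following definition collects the properties of this function which do not refer to $n$.

\begin{defn}[Lieb gauge]
A \emph{Lieb gauge} is a continuous, homogeneous, psh function $f:\M\to[0,\infty)$ such that
\begin{equation}\label{eqn:cs}
f(Y)^2\le f(P)f(Q)\quad\text{whenever }Y\lhd(P,Q).
\end{equation}
The set of Lieb gauges is denoted by $\LL$.
\end{defn}

The relation $Y\lhd(P,Q)$ is unchanged if $(P,Q)$ is replaced by $(tP,Q/t)$ with $t>0$. Therefore~\eqref{eqn:cs} is equivalent to the linear condition $2f(Y)\le f(P)+f(Q)$, and $\LL$ is a convex cone.

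\begin{exmp}\label{exmp:poly}
If $W\succeq0$ acts on $\mathcal H^{\otimes n}$, then $\abs{p_W}^{1/n}\in\LL$. Indeed, $Y\lhd(P,Q)$ implies $Y^{\otimes n}\lhd(P^{\otimes n},Q^{\otimes n})$. In particular $\abs{\det Y}^{1/d}$ is a Lieb gauge, and so is $\abs{\tr[EY]}$ for $E\succeq0$.
\end{exmp}

\begin{exmp}
The trace norm is a Lieb gauge, since $Y\lhd(P,Q)$ means that $Y=P^{1/2}CQ^{1/2}$ for a contraction $C$.
\end{exmp}

\begin{prop}\label{prop:basic}
The cone $\LL$ is closed under weighted geometric means, composition with completely positive maps, and suprema which are finite and continuous. If $f\in\LL$ and $0\preceq P\preceq Q$, then $f(P)\le f(Q)$. If $f\in\LL$ and $f\le1$ on $\D$, then $f\le\norm\wc_1$ on $\M$.
\end{prop}
\begin{proof}
The closure properties follow from the definition and the plurisubharmonicity of $\log f$. For the other claims, apply~\eqref{eqn:cs} to $P\lhd(Q,Q)$ and to $Y\lhd(\abs{Y^\dag},\abs Y)$.
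\end{proof}

For $r\in\mathbb R$, the two norm constraints in~\eqref{eqn:rains} correspond to the function
\[
\nu_r(Y)\coloneqq\min\{\norm Y_1,\ e^{-r}\norm{Y^\Gamma}_1\}.
\]
For $r\ge0$ we define its \emph{envelope}
\[
f_r(Y)\coloneqq\sup\{f(Y):f\in\LL,\ f\le\nu_r\}.
\]

\begin{prop}\label{prop:envelope}
The envelope $f_r$ is a Lieb gauge. It is $d$-Lipschitz in the trace norm, and satisfies $f_r\ge(e^{-r}/d)\norm\wc_1$.
\end{prop}
\begin{proof}
Given $f\in\LL$ with $f\le\nu_r$, let $\hat f(Y)\coloneqq\sup_{Z\in\M}\{f(Y+Z)-d\norm Z_1\}$. As $\nu_r$ is $d$-Lipschitz, we have $f\le\hat f\le\nu_r$. The function $\hat f$ is $d$-Lipschitz, homogeneous and psh. If $Y\lhd(P,Q)$, then $Y+Z\lhd(P+\abs{Z^\dag},Q+\abs Z)$, and so
\[
2f(Y+Z)-2d\norm Z_1\le f(P+\abs{Z^\dag})+f(Q+\abs Z)-2d\norm Z_1\le\hat f(P)+\hat f(Q).
\]
Thus $\hat f\in\LL$, and $f_r$ is a supremum of $d$-Lipschitz Lieb gauges. The lower bound holds because $(e^{-r}/d)\norm\wc_1\le\nu_r$ by~\eqref{eqn:gamma}.
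\end{proof}

Our construction requires gauges which decrease at most quadratically in imaginary directions.

\begin{defn}[Regular gauge]
A Lieb gauge $f$ is \emph{regular} if it is positive away from the origin and there is a constant $C_0$ such that
\begin{equation}\label{eqn:regular}
f(X+iZ)\ge f(X)\exp(-C_0\norm Z_2^2)
\end{equation}
for all $X\in\D$ and all traceless Hermitian $Z$.
\end{defn}

\begin{prop}\label{prop:regular}
Let $f\in\LL$ be positive away from the origin, with $f\le\nu_r$ for some $r\in\mathbb R$. For every $s>0$ there is a regular gauge $f^{[s]}$ such that $e^{-d^2s}f\le f^{[s]}\le\nu_r$ and
\begin{equation}\label{eqn:reg-states}
f^{[s]}(X)=\sup_{\alpha\succeq s\I}f(X+\alpha)e^{-d\tr\alpha}\quad\text{for all }X\in\D .
\end{equation}
\end{prop}
\begin{proof}
Define
\[
f^{[s]}(Y)\coloneqq\sup\bigl\{f(Y+\omega\tr Y)\,e^{-d(\tr\alpha+\tr\beta)/2}:\omega\lhd(\alpha,\beta),\ \alpha,\beta\succeq s\I\bigr\}.
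\]
Put $t=(\tr\alpha+\tr\beta)/2$, so that $\norm\omega_1\le t$. By~\eqref{eqn:gamma}, each term of the supremum is at most $(1+dt)e^{-dt}\nu_r(Y)$. Hence $f^{[s]}\le\nu_r$. The same bound shows that $f^{[s]}$ is a locally uniform limit of suprema over compact parameter sets. It is therefore continuous, and so it is homogeneous and psh. The choice $\omega=0$, $\alpha=\beta=s\I$ gives the lower bound.

If $Y\lhd(P,Q)$ and $\omega\lhd(\alpha,\beta)$, then $\abs{\tr Y}^2\le\tr P\tr Q$, and so
\[
Y+\omega\tr Y\lhd(P+\alpha\tr P,\ Q+\beta\tr Q).
\]
Thus the term for $Y$ with parameters $(\omega,\alpha,\beta)$ is at most the geometric mean of the term for $P$ with parameters $(\alpha,\alpha,\alpha)$ and the term for $Q$ with parameters $(\beta,\beta,\beta)$. This proves~\eqref{eqn:cs} for $f^{[s]}$. Taking $Y=P=Q=X$ proves~\eqref{eqn:reg-states}.

Finally, let $Y=X+iZ$ and $\alpha\succeq s\I$. Choose $\omega=\alpha-iZ$ and $\beta=\omega^\dag\alpha^{-1}\omega=\alpha+Z\alpha^{-1}Z$. Then $Y+\omega=X+\alpha$ and $\tr\beta\le\tr\alpha+\norm Z_2^2/s$. By~\eqref{eqn:reg-states}, we obtain~\eqref{eqn:regular} with $C_0=d/(2s)$.
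\end{proof}

Let $f\in\LL$ be positive away from the origin. By~\eqref{eqn:cs},
\begin{equation}\label{eqn:h}
h_f(a)\coloneqq\sqrt{f(aa^\dag)}=\sup_{b\ne0}\frac{f(ab^\dag)}{\sqrt{f(bb^\dag)}}.
\end{equation}
Hence $h_f$ is psh, and Proposition~\ref{prop:siciak} applies to it. This lets us approximate $f$ by positive polynomials on the set of states.

\begin{prop}\label{prop:approx}
Let $f\in\LL$ be positive away from the origin, and let $\delta>0$. There is a positive definite polynomial $p$, of some degree $m$, such that $e^{-\delta m}f^m\le p\le f^m$ on $\D$. Every power of $p$ has the same property.
\end{prop}
\begin{proof}
By Proposition~\ref{prop:siciak} and compactness of the unit sphere, finitely many homogeneous polynomials, say $J$ of them, approximate $h_f$ within a factor $e^{-\delta/4}$. Taking powers, we obtain for arbitrarily large $m$ polynomials $q_1,\dots,q_J$ of degree $m$ with $e^{-\delta m/4}h_f^m\le\max_j\abs{q_j}\le h_f^m$. Using the Haar measure on the unitary group, define the positive semidefinite kernel
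\[
k(a,b)\coloneqq\frac1{2J}\sum_{j=1}^J\int q_j(aU)\overline{q_j(bU)}\,dU .
\]
The identity $k(aG,b)=k(a,bG^\dag)$ holds for unitary $G$. Both sides are holomorphic polynomials in $G$, so it holds for all $G\in\M$. Hence $k(a,b)=p_0(ab^\dag)$ with $p_0(Y)\coloneqq k(Y,\I)$, and $p_0$ is positive by Lemma~\ref{lem:symbol}(a). As $h_f(aU)=h_f(a)$, we have $e^{-\delta m/2}f^m/(2J)\le p_0\le f^m/2$ on $\D$. Take $m$ large, and let $p(Y)=p_0(Y)+\varepsilon(\tr Y)^m$ for a small $\varepsilon>0$.
\end{proof}

Proposition~\ref{prop:approx} does not bound $p$ by $f^m$ away from the positive semidefinite cone. It therefore does not give the bound on the partial transpose that~\eqref{eqn:rains} requires. This is the main difficulty, and we resolve it in Section~\ref{sec:correction}.

\section{A Single-Copy Formula}

We now show that the envelope determines the asymptotic behaviour of Rains's programs.

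\begin{thm}\label{thm:main}
Let $\rho\in\D$.
\begin{enumerate}[label=(\alph*)]
\item For every $r\ge0$, we have $F_n(\rho,r)\le f_r(\rho)^n$ for all $n$, and
\[
\lim_{n\to\infty}F_n(\rho,r)^{1/n}=f_r(\rho).
\]
\item The PPT distillable entanglement is
\[
\ED(\rho)=\max\{r\ge0:f_r(\rho)=1\}.
\]
If $0\le r<\ED(\rho)$, then $1-F_n(\rho,r)$ tends to zero exponentially fast. If $r>\ED(\rho)$, then $F_n(\rho,r)$ tends to zero exponentially fast.
\end{enumerate}
\end{thm}

The proof is given at the end of this section.

\begin{rem}
Since $f_r$ is the largest Lieb gauge below $\nu_r$, the formula in (b) is a restatement of~\eqref{eqn:main}. The function $f_r$ does not depend on $\rho$.
\end{rem}

\begin{rem}
Part (b) contains the strong converse. Tolerating any fixed error smaller than one does not increase the rate, and neither does tolerating a fidelity of $e^{-o(n)}$.
\end{rem}

The proof has three ingredients. The first turns a gauge which attains its maximum at a state $\sigma$ into a test which accepts $\sigma$ with high probability.

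\begin{prop}\label{prop:test}
Let $f\in\LL$ be positive away from the origin, with $f\le\norm\wc_1$ and $f(\sigma)=1$ for some $\sigma\in\D$. For every $\delta>0$ there are $c>0$ and $l\in\mathbb N$ such that, for every sufficiently large multiple $n$ of $l$, some $T\in\Sy_n$ satisfies
\[
0\preceq T\preceq\I,\qquad p_T(\sigma)\ge1-e^{-cn},\qquad p_T\le e^{\delta n}f^n\ \text{ on }\D .
\]
\end{prop}
\begin{proof}
Let $\varepsilon=\delta/8$ and $a_0=\sigma^{1/2}$. Then $h_f\le\norm\wc_2$ and $h_f(a_0)=\norm{a_0}_2=1$. For $\zeta\in\mathbb C$, let $R_\zeta:\M\to\M$ fix $a_0$ and multiply its orthogonal complement by $\zeta$. This map is unitary when $\abs\zeta=1$. Choose an open arc $\Lambda$ of the unit circle around $1$ such that $h_f\circ R_\zeta\le e^\varepsilon h_f$ for $\zeta\in\Lambda$.

As $t\uparrow1$, the real part of $t\zeta/(1-t\zeta)$ tends to $-1/2$ uniformly on the rest of the circle. Fix $t$ close to $1$, and then a small $\lambda>0$. The function $k(\zeta)=\exp(\lambda t\zeta/(1-t\zeta))$ then satisfies $k(0)=1$, $\abs k\le e^\varepsilon$ on $\Lambda$, and $\abs k\le e^{-2\eta}$ on the rest of the circle, for some $\eta\in(0,\varepsilon]$.

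By Proposition~\ref{prop:siciak}, there is an $l$ such that for every multiple $n$ of $l$ some homogeneous polynomial $q$ of degree $n$ satisfies $q(a_0)=1$ and $\abs q\le e^{\eta n}h_f^n$. The mean value property gives
\[
(\tr[a_0a])^n=q(R_0a)=\frac1{2\pi}\int_0^{2\pi}q(R_{e^{i\theta}}a)\,k(e^{i\theta})^n\,d\theta .
\]
The part of this integral over $\Lambda$ is a homogeneous polynomial in $a$, so it equals $p_V(a)$ for some $V\in\Sy_n$. Estimating the two parts separately, we find
\[
\abs{p_V(a)}\le e^{3\varepsilon n}h_f(a)^n,\qquad\abs{p_V(a)-(\tr[a_0a])^n}\le e^{-\eta n}\norm a_2^n .
\]
Apply Lemma~\ref{lem:symbol}(d) to the first bound with $a=X^{1/2}U$, and Lemma~\ref{lem:symbol}(c) to the second. For all $X\in\D$ this gives
\begin{equation}\label{eqn:V}
\norm{V(X^{1/2})^{\otimes n}}_1\le\kappa_ne^{3\varepsilon n}f(X)^{n/2},\qquad\norm{V-a_0^{\otimes n}}_2\le\kappa_ne^{-\eta n}.
\end{equation}

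From the compact set $\{X^{\otimes n}/f(X)^n:X\in\D\}$, choose a basis $S_1,\dots,S_J$ of its real span which has maximal volume. Here $J\le\kappa_n$. By Cramer's rule, every element of the set has coefficients in $[-1,1]$ in this basis. Hence $S\coloneqq\sum_jS_j$ satisfies $X^{\otimes n}\preceq f(X)^nS$ for all $X\in\D$. By~\eqref{eqn:V} and the subadditivity of $P\mapsto\tr\sqrt P$,
\[
\norm{VS^{1/2}}_1=\tr\sqrt{VSV^\dag}\le\sum_j\tr\sqrt{VS_jV^\dag}\le\kappa_n^2e^{3\varepsilon n}.
\]
Let $P=V^\dag V$ and $Q=e^{-\delta n}S$, and let $T\in\Sy_n$ be the projector onto the positive eigenspaces of $P-Q$. The Powers--St\o rmer inequality $\norm{P^{1/2}-Q^{1/2}}_2^2\le\norm{P-Q}_1$ gives
\[
\tr[P(\I-T)]+\tr[QT]=\tfrac12(\tr P+\tr Q-\norm{P-Q}_1)\le\norm{P^{1/2}Q^{1/2}}_1\le\kappa_n^2e^{-\varepsilon n}.
\]
For large $n$ it follows that $\tr[ST]\le e^{\delta n}$, and so $p_T\le e^{\delta n}f^n$ on $\D$. Moreover, $\norm{P-\sigma^{\otimes n}}_1$ is exponentially small by~\eqref{eqn:V}, and hence so is $1-p_T(\sigma)$.
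\end{proof}

The second ingredient is the correction step described in the introduction.

\begin{prop}\label{prop:correction}
Let $f\le\norm\wc_1$ be a regular gauge, let $\NN$ be a strictly positive channel, and let $r\in\mathbb R$ satisfy $f(\NN(Y))\le e^{-r}\norm{Y^\Gamma}_1$ for all $Y\in\M$. For every rational $\gamma\in(0,1)$ there are $\delta>0$ and $m\in\mathbb N$, with $\gamma m\in\mathbb N$, such that the following holds for every sufficiently large multiple $n$ of $m$ and $N=(1+\gamma)n$.

Suppose that $T\in\Sy_n$ satisfies $T\succeq0$ and $p_T\le e^{\delta n}f^n$ on $\D$. Let $\widetilde T\in\Sy_N$ be the symmetrization of $(\NN^\dag)^{\otimes n}(T)\otimes\I^{\otimes\gamma n}$. Then there is a $W\in\Sy_N$ with
\[
\widetilde T\preceq W\preceq\widetilde T+e^{-\delta n}\I\quad\text{and}\quad\norm{W^\Gamma}_\infty\le e^{-rn}(ed)^{\gamma n}.
\]
\end{prop}
\begin{proof}
See Section~\ref{sec:correction}.
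\end{proof}

Proposition~\ref{prop:test} needs the exact equality $f(\sigma)=1$, which is lost when $f_r$ is made regular. The third ingredient restores it.

\begin{lem}\label{lem:center}
Suppose that $f_r(\rho)=1$, and let $r'<r$. There are a regular gauge $f\le\norm\wc_1$ and a strictly positive channel $\NN$ such that $f(\NN(\rho))=1$ and $f(\NN(Y))\le e^{-r'}\norm{Y^\Gamma}_1$ for all $Y\in\M$.
\end{lem}
\begin{proof}
Choose positive definite matrices $E_j$ which sum to $\I$ and span $\M$. Put $\pi_j=\tr[E_j\rho]$ and $g(Y)=\prod_j\abs{\tr[E_jY]/\pi_j}^{\pi_j}$, so that $g\in\LL$. On $\D$, the function $-\log g$ is a Kullback--Leibler divergence. Hence $g\le1$ on $\D$, with equality only at $\rho$.

Fix $\eta\in(0,1/2)$ such that $r_1\coloneqq r-2\eta(r+\log d)>r'$. For $t\in(0,\eta)$, define the Lieb gauge
\[
g_t\coloneqq\max\Bigl\{f_r^{1-\eta-t}\,g^\eta\,\abs{\det}^{t/d},\ \frac{e^{-r}}{2d}\norm\wc_1\Bigr\}.
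\]
Both $g$ and $\abs\det^{1/d}$ are at most $\norm\wc_1$, so~\eqref{eqn:gamma} gives $g_t\le\nu_{r_1}$. Let $\mu_t=\max_\D g_t$. Evaluating at $(1-t)\rho+t\I/d$ and using monotonicity gives $\mu_t\ge(1-t)(t/d)^t$, so $\mu_t\to1$ as $t\to0$. For small $t$, every maximizer $X$ therefore satisfies $\det X>0$ and $g(X)^\eta\ge\mu_t$. Thus the maximizers are positive definite, and tend to $\rho$ as $t\to0$.

Now fix a small $t$. The maximum of $g_t^{[s]}$ over $\D$ is at least $e^{-d^2s}\mu_t$. The terms of~\eqref{eqn:reg-states} can be written as
\[
(1+\tr\alpha)e^{-d\tr\alpha}\,g_t\Bigl(\frac{X+\alpha}{1+\tr\alpha}\Bigr).
\]
Such a term is close to $\mu_t$ only if $\tr\alpha$ is small and $X$ is close to a maximizer of $g_t$. We can therefore choose $s=s(t)\le t$ and a maximizer $\sigma_t$ of $g_t^{[s]}$ on $\D$ such that $\sigma_t\succ0$, and such that $\sigma_t\to\rho$ and $g_t^{[s]}(\sigma_t)\to1$ as $t\to0$. Let $f=g_t^{[s]}/g_t^{[s]}(\sigma_t)$. This gauge is regular, $f(\sigma_t)=1$, and $f\le\norm\wc_1$ by Proposition~\ref{prop:basic}.

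It remains to map $\rho$ to $\sigma_t$. Let $\Pi$ be the support projector of $\rho$, and let $G=\I+(\sigma_t^{1/2}-\rho^{1/2})\rho^{-1/2}$, with the inverse taken on the support. Then $G\rho G^\dag=\sigma_t^{1/2}\Pi\sigma_t^{1/2}\preceq\sigma_t$. The matrix $L=G/((1+t)\max\{1,\norm G_\infty\})$ satisfies $L^\dag L\prec\I$ and $L\rho L^\dag\prec\sigma_t$. Hence
\[
\NN(Y)\coloneqq LYL^\dag+\tr[(\I-L^\dag L)Y]\,\frac{\sigma_t-L\rho L^\dag}{\tr[\sigma_t-L\rho L^\dag]}
\]
is a strictly positive channel with $\NN(\rho)=\sigma_t$. As $t\to0$ we have $L\to\I$, so $\NN$ tends to the identity map. Therefore $f(\NN(Y))\le(1+o(1))e^{-r_1}\norm{Y^\Gamma}_1$ uniformly in $Y$, and any sufficiently small $t$ will do.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $W$ be feasible for $F_n(\rho,r)$. Then $\abs{p_W}^{1/n}$ is a Lieb gauge by Example~\ref{exmp:poly}, and it is at most $\nu_r$ by H\"older's inequality. Hence $F_n(\rho,r)\le f_r(\rho)^n$.

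For the limit in (a), fix $s\in(0,1)$ and a rational $\gamma\in(0,1)$. Let $f=f_r^{[s]}$ and $\NN(Y)=(1-s)Y+s(\tr Y)\I/d$. Since $\norm{\NN(Y)^\Gamma}_1\le\norm{Y^\Gamma}_1$, the hypotheses of Proposition~\ref{prop:correction} hold. By Proposition~\ref{prop:approx}, for all multiples $n$ of a fixed integer there is a $T\succeq0$ in $\Sy_n$ with $e^{-sn}f^n\le p_T\le f^n$ on $\D$. Proposition~\ref{prop:basic} and Lemma~\ref{lem:symbol}(b) give $\norm T_\infty\le\kappa_n^2$. For a suitable large $n$, let $W$ be given by Proposition~\ref{prop:correction}. Then $(de^{r+1})^{-\gamma n}W$ is feasible for $F_N(\rho,r)$, and
\[
p_W(\rho)\ge p_T(\NN(\rho))\ge\bigl(e^{-s}f(\NN(\rho))\bigr)^n\ge\bigl((1-s)e^{-s-d^2s}f_r(\rho)\bigr)^n .
\]
Therefore $F_N(\rho,r)^{1/N}\ge F_N(\rho,r)^{1/n}\ge(de^{r+1})^{-\gamma}(1-s)e^{-s-d^2s}f_r(\rho)$. As $F_n(\rho,r)^{1/n}$ converges to its supremum, letting $s,\gamma\to0$ proves (a).

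For (b), note that $f_0(\rho)=1$, as witnessed by $\abs{\tr Y}$, and that $f_r(\rho)\le e^{-r}\norm{\rho^\Gamma}_1$. Also $e^{-t}f_r\le f_{r+t}\le f_r$ for $t\ge0$. Hence $r^*\coloneqq\max\{r\ge0:f_r(\rho)=1\}$ exists. For $r>r^*$, the fidelity decays exponentially by (a).

Now let $0\le r<r^*$. Choose $r'\in(r,r^*)$ and a rational $\gamma\in(0,1)$ with $r'-\gamma\log(ed)>(1+\gamma)r$. Take $f$ and $\NN$ from Lemma~\ref{lem:center}, applied to $r^*$ and $r'$. Take $\delta$ from Proposition~\ref{prop:correction}, applied with rate $r'$. Finally, take $T$ from Proposition~\ref{prop:test}, applied with this $\delta$ and with $\sigma=\NN(\rho)$. For all large multiples $n$ of a fixed integer, Proposition~\ref{prop:correction} yields $W\in\Sy_N$ with
\[
0\preceq W\preceq(1+e^{-\delta n})\I,\qquad p_W(\rho)\ge1-e^{-cn},\qquad\norm{W^\Gamma}_\infty\le e^{-r'n}(ed)^{\gamma n}.
\]
Given a large block length $N'$, choose the largest such $N\le N'$, so that $N'-N$ is bounded. By the choice of $\gamma$, the operator $(1+e^{-\delta n})^{-1}W\otimes\I^{\otimes(N'-N)}$ is feasible for $F_{N'}(\rho,r)$. Hence $1-F_{N'}(\rho,r)$ decays exponentially, and $\ED(\rho)=r^*$.
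\end{proof}

\section{Correcting Positive Operators}\label{sec:correction}

In this section we prove Proposition~\ref{prop:correction}. The idea is to keep the symbol of $\widetilde T$ near the set of states, cut it off elsewhere, and restore holomorphy with H\"ormander's theorem. We then show that the error is small in the semidefinite order, so that positivity can be recovered.

We work on the affine space $\A\coloneqq\{Y\in\M:\tr Y=1\}$, which we identify isometrically with $\mathbb C^{d^2-1}$ by taking $\I/d$ as the origin. On $\A$, define
\[
\phi(Y)\coloneqq\min_{X\in\D}\norm{Y-X}_2\quad\text{and}\quad\ell(Y)\coloneqq\log\norm Y_1 .
\]
The function $\phi$ is convex and $\ell$ is psh. They satisfy
\begin{equation}\label{eqn:ell}
13\,\ell\ge\min\{\phi^2,1\}.
\end{equation}
To see this, let $t=\norm Y_1\ge1$. The claim is clear if $t\ge2$. Otherwise write $Y=ab^\dag$ with $\norm a_2^2=\norm b_2^2=t$, so that $\norm{a-b}_2^2=2(t-1)$. Comparing $Y$ with the state $bb^\dag/t$ gives $\phi(Y)\le\sqrt{2t(t-1)}+t-1\le3\sqrt{t-1}$, and $9(t-1)\le13\log t$ on $[1,2]$.

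The first lemma provides the weight for H\"ormander's theorem. It joins two psh functions which differ by $O(\phi^2)$, at the cost of an arbitrarily small multiple of $\phi^2$. The cost is kept small by spreading the transition over many scales.

\begin{lem}\label{lem:glue}
For all $C,\tau_0,\beta>0$ there is a $\tau\in(0,\tau_0)$ with the following property. Let $u\le v$ be continuous psh functions on $\A$ with $v\le u+C\phi^2$ on $\{\phi\le\tau_0\}$. Then there is a continuous psh function $w\le v+2\beta\phi^2$ such that
\[
w=v+\beta\phi^2\ \text{ on }\{\phi\le\tau\}\quad\text{and}\quad w=u+\beta\phi^2\ \text{ on }\{\phi\ge\tau_0\}.
\]
\end{lem}
\begin{proof}
Fix a smooth $\chi:[0,\infty)\to[-1,1]$ with $\chi=-1$ on $[0,1/4]$, $\chi(1/2)=1$, and $\chi=0$ on $[3/4,\infty)$. Choose an integer $J$ such that $C'\coloneqq C/J$ satisfies $C'\max\{16,\sup\abs{\chi''}\}\le\beta$. For $0\le j\le J$, put
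\[
\tau_j=4^{-j}\tau_0,\qquad\chi_j(t)=C'\tau_j^2\chi(t/\tau_j),\qquad u_j=(1-j/J)u+(j/J)v+\beta\phi^2 .
\]
The function $\beta t^2+\chi_j(t)$ is convex and nondecreasing, so $u_j+\chi_j(\phi)$ is psh. Also $\chi_j(t)\le16C't^2\le\beta t^2$.

Let $j<J$. On $\{\phi\le\tau_0\}$ we have $0\le u_{j+1}-u_j\le C'\phi^2$. Hence $u_j+\chi_j(\phi)$ is strictly larger than $u_{j+1}$ where $\phi=\tau_j/2$, and strictly smaller where $\phi\le\tau_{j+1}$. It follows that
\[
w_j\coloneqq\begin{cases}\max\{u_j+\chi_j(\phi),u_{j+1}\}&\text{if }\phi<\tau_j/2,\\u_j+\chi_j(\phi)&\text{otherwise}\end{cases}
\]
is continuous and psh. It equals $u_j$ near $\{\phi\ge\tau_j\}$, it equals $u_{j+1}$ near $\{\phi\le\tau_{j+1}\}$, and it is at most $v+2\beta\phi^2$. Set $\tau=\tau_J$. Define $w$ to be $u_0$ on $\{\phi\ge\tau_0\}$, $w_j$ on $\{\tau_{j+1}\le\phi\le\tau_j\}$, and $u_J$ on $\{\phi\le\tau\}$.
\end{proof}

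For the rest of this section, $f$, $\NN$, $r$ and $\gamma$ are as in Proposition~\ref{prop:correction}. For a homogeneous polynomial $p$ of degree $n$ with $\gamma n\in\mathbb N$, we write
\[
\tilde p(Y)\coloneqq p(\NN(Y))(\tr Y)^{\gamma n}.
\]
Thus $\tilde p_T$ is the symbol of $\widetilde T$. We also set $h(a)\coloneqq f(\NN(aa^\dag))^{1/2}\norm a_2^\gamma$.

\begin{lem}\label{lem:cutoff}
There is a $\delta\in(0,\gamma/8]$ such that the following holds for all sufficiently large $n$ with $\gamma n\in\mathbb N$. For every positive polynomial $p$ of degree $n$ with $p\le f^n$ on $\D$, there is a Hermitian polynomial $q$ of degree $N=(1+\gamma)n$ such that, for all $Y,a,b\in\M$,
\begin{align}
\abs{q(Y)}&\le e^{-rn}e^{\gamma n/2}d^{\gamma n}\norm{Y^\Gamma}_1^N,\label{eqn:far}\\
\abs{q(ab^\dag)-\tilde p(ab^\dag)}&\le e^{-8\delta n}h(a)^nh(b)^n.\label{eqn:near}
\end{align}
\end{lem}
\begin{proof}
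All constants below are independent of $n$ and $p$.

\emph{Step 1: comparison near the states.} The Lieb gauge $g\coloneqq\max\{f,\abs p^{1/n}\}$ equals $f$ on positive semidefinite matrices. On $\A$, let $u=\log(f\circ\NN)$ and $v=\log(g\circ\NN)$. These functions are continuous and psh, with $u\le v$ and $\abs{\tilde p}\le e^{nv}$.

Write $\NN(Y)=X+iZ$ with $X$ and $Z$ Hermitian. Since $\NN$ is strictly positive, there are $\lambda>0$ and $\tau_0\in(0,1)$ such that $X$ is a state with $X\succeq\lambda\I$ whenever $\phi(Y)\le\tau_0$. Moreover, $Z$ is traceless and $\norm Z_2=O(\phi(Y))$. We have $X+iZ\lhd(X,X+ZX^{-1}Z)$, so monotonicity gives
\[
g(X+iZ)^2\le f(X)f(X+ZX^{-1}Z)\le f(X)^2(1+\norm Z_2^2/\lambda^2).
\]
Together with~\eqref{eqn:regular}, this shows that $v\le u+C\phi^2$ on $\{\phi\le\tau_0\}$ for a constant $C$. We decrease $\tau_0$ so that $C\tau_0^2\le\gamma/4$.

\emph{Step 2: the weight.} Let $\beta=\gamma/52$, so that $\gamma\ell/2\ge2\beta\min\{\phi^2,1\}$ by~\eqref{eqn:ell}. Take $\tau$ and $w$ from Lemma~\ref{lem:glue}, and set $\delta\coloneqq\beta\tau^2/40$. Define
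\[
\psi\coloneqq\begin{cases}\max\{w,\ u+\gamma\ell/2-\beta/2\}&\text{if }\phi<1,\\u+\gamma\ell/2-\beta/2&\text{otherwise.}\end{cases}
\]
Where $\phi=1$ we have $w=u+\beta<u+\gamma\ell/2-\beta/2$, so $\psi$ is continuous and psh. By construction,
\begin{equation}\label{eqn:psi}
\psi\le\min\{v,\ u+\gamma/4\}+\gamma\ell/2\ \text{ on }\A,\qquad\psi\ge v+10\delta\ \text{ on }\{\tau/2\le\phi\le\tau\}.
\end{equation}

\emph{Step 3: the cutoff.} Fix a smooth $\xi:\A\to[0,1]$ which equals $1$ on $\{\phi\le\tau/2\}$ and is supported in $\{\phi<\tau\}$. By~\eqref{eqn:psi}, we have $\abs{\tilde p}e^{-n\psi}\le e^{-10\delta n}$ on the support of $\bar\partial\xi$. Proposition~\ref{prop:hormander}, with weight $2n\psi$, gives a function $s$ with $\bar\partial s=\tilde p\,\bar\partial\xi$ and
\begin{equation}\label{eqn:s}
\int_\A\abs{s(Y)}^2e^{-2n\psi(Y)}\norm Y_1^{-4}\,dY\le C_1e^{-20\delta n}.
\end{equation}
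The function $q\coloneqq\xi\tilde p-s$ is holomorphic on $\A$, and so is $q-\tilde p=-(1-\xi)\tilde p-s$. On the support of $\xi$ we have $v\le u+\gamma/4$, and on the support of $1-\xi$ we have $\gamma\ell/2\ge10\delta$. Hence
\begin{equation}\label{eqn:pieces}
\abs{\xi\tilde p}\le e^{n(u+\gamma/4)}\quad\text{and}\quad\abs{(1-\xi)\tilde p}\le e^{n(v+\gamma\ell/2-10\delta)}.
\end{equation}

\emph{Step 4: pointwise bounds.} Let $Y=ab^\dag\in\A$, where we may assume that $\norm a_2=\norm b_2\ge1$. For traceless $Z$, inequality~\eqref{eqn:cs} gives
\[
2v(Y+Z)\le\log f\bigl(\NN(aa^\dag+\abs{Z^\dag})\bigr)+\log f\bigl(\NN(bb^\dag+\abs Z)\bigr).
\]
The functions $\log f$ and $\log\norm\wc_1$ are uniformly continuous on $\{\norm\wc_1\ge1\}$. Hence there is a radius $\varepsilon>0$, independent of $a$ and $b$, such that on the ball $\mathcal B\subset\A$ of radius $\varepsilon$ around $Y$,
\begin{align*}
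u+\gamma\ell/2&\le u(Y)+\gamma\ell(Y)/2+\delta,\\
v+\gamma\ell/2&\le\tfrac12\log\bigl[f(\NN(aa^\dag))f(\NN(bb^\dag))\bigr]+\gamma\ell(Y)/2+\delta .
\end{align*}
The value at $Y$ of a holomorphic function is bounded by a constant times its $L^2(\mathcal B)$ norm. Using~\eqref{eqn:psi}, \eqref{eqn:s} and~\eqref{eqn:pieces}, we obtain
\begin{align*}
\abs{q(Y)}&\le C_2\,e^{(\gamma/4+\delta)n}f(\NN(Y))^n\norm Y_1^{\gamma n/2+2},\\
\abs{q(Y)-\tilde p(Y)}&\le C_2\,e^{-9\delta n}\bigl[f(\NN(aa^\dag))f(\NN(bb^\dag))\bigr]^{n/2}\norm Y_1^{\gamma n/2+2}.
\end{align*}
For large $n$ we have $C_2\le e^{\delta n}$ and $\gamma n/2+2\le\gamma n$. Since $1\le\norm Y_1\le\norm a_2\norm b_2$ and $\norm Y_1\le d\norm{Y^\Gamma}_1$, this proves~\eqref{eqn:far} and~\eqref{eqn:near} for $Y=ab^\dag\in\A$.

By Liouville's theorem, $q$ is a polynomial of degree at most $N$ on $\A$. It therefore extends to a homogeneous polynomial of degree $N$ on $\M$. Both bounds extend by homogeneity and continuity. Finally, both bounds are preserved if we replace $q$ by its Hermitian part $\frac12(q(Y)+\overline{q(Y^\dag)})$.
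\end{proof}

The next lemma converts a pointwise bound such as~\eqref{eqn:near} into an operator inequality.

\begin{lem}\label{lem:dominate}
Let $k$ be a positive definite polynomial of degree $l$, and let $\delta>0$. For all sufficiently large $M$, every Hermitian polynomial $q$ of degree $Ml$ with
\[
\abs{q(ab^\dag)}\le\bigl[k(aa^\dag)k(bb^\dag)\bigr]^{M/2}\quad\text{for all }a,b\in\M
\]
satisfies $-e^{\delta M}k^M\preceq q\preceq e^{\delta M}k^M$.
\end{lem}
\begin{proof}
Write $k=p_K$ with $K\in\Sy_l$, and let $\Phi(a)=K^{1/2}a^{\otimes l}\in\Sy_l$. Then $k(ab^\dag)=\langle\Phi(b),\Phi(a)\rangle$. Fix orthonormal coordinates on $\Sy_l$. Since $K$ is invertible, the coordinates of $\Phi$ form a basis of the homogeneous polynomials of degree $l$. This has two consequences. First, $\mathcal C\coloneqq\Phi(\M)$ is an invertible linear image of the Veronese cone, so it is a closed algebraic variety. Second, $q(ab^\dag)=\hat q(\Phi(a),\overline{\Phi(b)})$ for some polynomial $\hat q$ of bidegree $(M,M)$.

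Let $\mathcal B$ be the open unit ball of $\Sy_l$, let $\mathcal V=(\mathcal C\times\overline{\mathcal C})\cap(\mathcal B\times\mathcal B)$, where the bar denotes complex conjugation, and let $\theta=e^{-\delta/4}$. By hypothesis, $\abs{\hat q}\le1$ on $\mathcal V$. By Proposition~\ref{prop:cartan}, the restriction of $\hat q$ to $\mathcal V$ has a holomorphic extension bounded by $C$ on $\theta\mathcal B\times\theta\mathcal B$, where $C$ does not depend on $M$ or $q$. The Taylor component of bidegree $(M,M)$ of this extension is obtained by averaging over phase rotations of the two variables. These rotations preserve $\mathcal V$. Hence this component still agrees with $\hat q$ on $\mathcal V$, and it is bounded by $C\theta^{-2M}$ on pairs of unit vectors. By~\eqref{eqn:coherent} in Appendix~\ref{appdx:symbol}, it follows that
\[
q(ab^\dag)=\langle\Phi(b)^{\otimes M},H\,\Phi(a)^{\otimes M}\rangle
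\]
for an operator $H$ with $\norm H_\infty\le(M+1)^{2\kappa_l}Ce^{\delta M/2}$. This is at most $e^{\delta M}$ for large $M$. As $q$ is Hermitian, we may replace $H$ by its Hermitian part. Then $e^{\delta M}\I\pm H\succeq0$, so the polynomials $e^{\delta M}k^M\pm q$ have positive semidefinite kernels. Lemma~\ref{lem:symbol}(a) completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:correction}]
Take $\delta$ from Lemma~\ref{lem:cutoff}. By Proposition~\ref{prop:approx}, there is a positive definite polynomial $p_0$ of degree $m$, with $\gamma m\in\mathbb N$, such that $e^{-\delta m}f^m\le p_0\le f^m$ on $\D$. The polynomial $k\coloneqq\tilde p_0$ is positive definite. For $n=Mm$, it satisfies
\begin{equation}\label{eqn:hk}
h(a)^n\le e^{\delta n/2}k(aa^\dag)^{M/2}.
\end{equation}
Let $R\in\Sy_N$ have symbol $k^M$. As $k\le1$ on $\D$, Proposition~\ref{prop:basic} and Lemma~\ref{lem:symbol}(b) give $0\preceq R\preceq\kappa_N^2\I$.

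Apply Lemma~\ref{lem:cutoff} to the polynomials $e^{-\delta n}p_T$ and $p_0^M$, and let $W_1,W_2\in\Sy_N$ be the resulting Hermitian operators. By~\eqref{eqn:near}, \eqref{eqn:hk} and Lemma~\ref{lem:dominate}, for large $n$ we have
\[
\pm(W_1-e^{-\delta n}\widetilde T)\preceq e^{-6\delta n}R\quad\text{and}\quad\pm(W_2-R)\preceq e^{-6\delta n}R\preceq R/2 .
\]
Hence $W\coloneqq e^{\delta n}W_1+2e^{-5\delta n}W_2$ satisfies
\[
\widetilde T\preceq W\preceq\widetilde T+4e^{-5\delta n}R\preceq\widetilde T+e^{-\delta n}\I .
\]
Finally, \eqref{eqn:far} and Lemma~\ref{lem:symbol}(b) give $\norm{W^\Gamma}_\infty\le3\kappa_N^2e^{(\delta+\gamma/2)n}d^{\gamma n}e^{-rn}$. Since $\delta\le\gamma/8$, this is at most $e^{-rn}(ed)^{\gamma n}$ for large $n$.
\end{proof}

\section{Applications}

\subsection{Computing the Distillable Entanglement}

Lower bounds on $\ED(\rho)$ come from protocols on finitely many copies. Call $(n,K,W)$ a \emph{protocol} if $n,K\in\mathbb N$ and $W$ is an operator on $\mathcal H^{\otimes n}$ with entries in $\mathbb Q[i]$ which is feasible for~\eqref{eqn:rains}.

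\begin{lem}\label{lem:lower}
For every $\rho\in\D$,
\begin{equation}\label{eqn:lower}
\ED(\rho)=\sup_{(n,K,W)}\frac{(2p_W(\rho)-1)\log K-\log2}{n},
\end{equation}
where the supremum is over all protocols.
\end{lem}
\begin{proof}
By Rains's theorem and twirling, a PPT operation maps $\rho^{\otimes n}$ to an isotropic state of local dimension $K$ and fidelity $F\ge p_W(\rho)$. Its coherent information is at least $(2F-1)\log K-\log2$. This rate can be distilled by one-way local operations and classical communication~\cite{devetak2005}, so each term is at most $\ED(\rho)$. Conversely, let $r=0$ or $0<r<\ED(\rho)$, and let $K=\lfloor e^{nr}\rfloor$. The feasible set of~\eqref{eqn:rains} is convex with nonempty interior, so its rational points are dense. Hence there are protocols with $p_W(\rho)\to1$ as $n\to\infty$, and the corresponding terms tend to $r$.
\end{proof}

Upper bounds come from Theorem~\ref{thm:main}. Suppose that $\rho$ has algebraic entries and that $e^r\ge1$ is rational. Introduce a real variable $x_Y$ for each $Y\in\M$ with algebraic entries, subject to $0\le x_Y\le\nu_r(Y)$. Consider the constraints
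\begin{subequations}\label{eqn:lp}
\begin{align}
x_{\lambda Y}&=\abs\lambda x_Y,\\
x_Y-x_Z&\le d\norm{Y-Z}_1,\\
2x_Y&\le x_P+x_Q\quad\text{if }Y\lhd(P,Q),\\
x_Y&\le\frac1J\sum_{j=1}^Jx_{Y+e^{2\pi ij/J}Z}+\frac{2\pi d}{J}\norm Z_1,\label{eqn:lp-d}
\end{align}
\end{subequations}
for all algebraic $\lambda,Y,Z,P,Q$ and all $J\in\mathbb N$. In the last term of~\eqref{eqn:lp-d} we round $2\pi$ up to $7$, so that all coefficients are algebraic. Fix an effective enumeration of these constraints. Let $\mathrm{LP}_k(r)$ be the maximum of $x_\rho$ subject to the first $k$ of them. This is a finite linear program, and it can be solved exactly.

\begin{lem}\label{lem:upper}
As $k\to\infty$, the values $\mathrm{LP}_k(r)$ decrease to $f_r(\rho)$.
\end{lem}
\begin{proof}
By Proposition~\ref{prop:envelope}, the choice $x_Y=f_r(Y)$ satisfies all of~\eqref{eqn:lp}, so $\mathrm{LP}_k(r)\ge f_r(\rho)$. Each variable lies in a compact interval. By a diagonal argument, there is a solution of all of~\eqref{eqn:lp} with $x_\rho=\lim_k\mathrm{LP}_k(r)$. It extends to a homogeneous Lipschitz function $f\le\nu_r$ on $\M$. This function satisfies~\eqref{eqn:cs} by density, and letting $J\to\infty$ in~\eqref{eqn:lp-d} shows that it is psh. Hence $f\in\LL$ and $x_\rho\le f_r(\rho)$.
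\end{proof}

\begin{algorithm}
\caption{Computation of the PPT distillable entanglement}\label{alg:main}
\begin{algorithmic}
\State \textbf{Input:} A state $\rho$ with algebraic entries and a rational tolerance $\varepsilon>0$.
\State \textbf{Initialize:} Enumerations of the protocols, and of the rates $r\ge0$ with $e^r$ rational.
\For{$k=1,2,\ldots$}
\State Let $L_k$ be the largest term of~\eqref{eqn:lower} among the first $k$ protocols.
\State Let $U_k$ be the smallest of the first $k$ rates with $\mathrm{LP}_k(r)<1$, or $+\infty$ if there is none.
\State Evaluate both to within $\varepsilon/4$, and stop if the results differ by less than $\varepsilon/2$.
\State If they do not, repeat this test once with precision $\varepsilon/(4k)$.
\EndFor
\State \textbf{Output:} The interval $[L_k,U_k]$.
\end{algorithmic}
\end{algorithm}

\begin{thm}\label{thm:alg}
Algorithm~\ref{alg:main} terminates on every input. It returns an interval of length at most $\varepsilon$ which contains $\ED(\rho)$.
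\end{thm}
\begin{proof}
By Lemma~\ref{lem:lower}, $L_k$ increases to $\ED(\rho)$. By Lemma~\ref{lem:upper}, $\mathrm{LP}_k(r)<1$ holds for some $k$ if and only if $f_r(\rho)<1$. By Theorem~\ref{thm:main}(b), this happens if and only if $r>\ED(\rho)$. Hence $U_k$ decreases to $\ED(\rho)$. The stopping test is therefore eventually passed, and passing it implies $U_k-L_k\le\varepsilon$.
\end{proof}

\begin{rem}
The strong converse exponent $-\log f_r(\rho)$ is computable as well. By Theorem~\ref{thm:main}(a) and Lemma~\ref{lem:upper}, both outer terms of $F_n(\rho,r)^{1/n}\le f_r(\rho)\le\mathrm{LP}_n(r)$ converge to the middle one.
\end{rem}

\subsection{Continuity}

\begin{cor}\label{cor:cont}
The function $\ED$ is continuous on $\D$, including at singular states.
\end{cor}
\begin{proof}
By~\eqref{eqn:lower}, $\ED$ is a supremum of continuous functions, so it is lower semicontinuous. By Theorem~\ref{thm:main}(b), $\{\rho:\ED(\rho)<r\}=\{\rho:f_r(\rho)<1\}$ for every $r\ge0$. This set is open because $f_r$ is continuous.
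\end{proof}

\section{Concluding Remarks}

We have shown that the asymptotic behaviour of Rains's semidefinite programs is governed by the largest Lieb gauge below an explicit function of one matrix. This determines the PPT distillable entanglement and the strong converse exponent of every state, and shows that both can be computed.

The main limitation is that our results are qualitative. The constant in Proposition~\ref{prop:cartan} is not explicit, and the linear programs~\eqref{eqn:lp} discretize a space of real dimension $2d^2$. Algorithm~\ref{alg:main} is therefore not a practical substitute for first-order methods such as those in~\cite{he2023}. It would be interesting to know whether $\ED(\rho)$ can be approximated in time polynomial in $d$, and whether the envelope can be found in closed form for Werner or isotropic states.

The partial transpose enters Section~\ref{sec:correction} only through a pointwise bound on symbols. Other asymptotic problems also combine positivity with several norm constraints. Examples are the PPT entanglement cost with vanishing error and the quantum capacity of a channel assisted by PPT codes. We expect the correction step to be useful for these problems, but we have not proved a formula for either.

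\appendix

\section{Proof for Lemma~\ref{lem:symbol}}\label{appdx:symbol}

The symmetric subspace of $(\mathbb C^k)^{\otimes n}$ has dimension $D\le(n+1)^k$. Its projector is $D\int(aa^\dag)^{\otimes n}\,da$, where $a$ is a uniformly distributed unit vector~\cite{christandl2009}. Inserting this projector, we find that every vector $V$ in this subspace and every operator $H$ on it satisfy
\begin{equation}\label{eqn:coherent}
\norm V_2\le D\max_{\norm a_2=1}\abs{\langle V,a^{\otimes n}\rangle},\qquad\norm H_\infty\le D^2\max_{\norm a_2=\norm b_2=1}\abs{\langle b^{\otimes n},Ha^{\otimes n}\rangle}.
\end{equation}
We apply this with $\mathbb C^k=\M$. The symmetric subspace is then $\Sy_n$, so $\dim\Sy_n\le\kappa_n$. The first inequality with $V=W^\dag$ gives (c).

Let $H$ be left multiplication by $W$ on $\Sy_n$. Then $\langle b^{\otimes n},Ha^{\otimes n}\rangle=p_W(ab^\dag)$. Left multiplication is a faithful $*$-representation of $\Sy_n$. Hence $\norm H_\infty=\norm W_\infty$, and $H\succeq0$ if and only if $W\succeq0$. Part (a) follows because the vectors $a^{\otimes n}$ span $\Sy_n$. Part (b) follows from~\eqref{eqn:coherent} and $\norm{ab^\dag}_1\le\norm a_2\norm b_2$.

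For (d), Schur--Weyl duality gives $W=\bigoplus_\lambda W_\lambda\otimes\I_{m_\lambda}$ and $U^{\otimes n}=\bigoplus_\lambda\pi_\lambda(U)\otimes\I_{m_\lambda}$. Here the $\pi_\lambda$ are inequivalent irreducible representations, whose dimensions $d_\lambda$ satisfy $\sum_\lambda d_\lambda^2=\dim\Sy_n$. By Schur orthogonality,
\[
m_\lambda W_\lambda=d_\lambda\int p_W(U)\,\pi_\lambda(U)^\dag\,dU .
\]
Therefore $\norm W_1=\sum_\lambda m_\lambda\norm{W_\lambda}_1\le\sum_\lambda d_\lambda^2\max_U\abs{p_W(U)}$, which proves (d).

\begin{thebibliography}{99}

\bibitem{rains1999} E.~M. Rains, ``Bound on distillable entanglement,'' \emph{Phys. Rev. A}, vol.~60, pp.~179--184, 1999.

\bibitem{rains2001} E.~M. Rains, ``A semidefinite program for distillable entanglement,'' \emph{IEEE Trans. Inf. Theory}, vol.~47, pp.~2921--2933, 2001.

\bibitem{he2023} K.~He, J.~Saunderson, and H.~Fawzi, ``A Bregman proximal perspective on classical and quantum Blahut-Arimoto algorithms,'' \emph{IEEE Trans. Inf. Theory}, vol.~70, 2024.

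\bibitem{devetak2005} I.~Devetak and A.~Winter, ``Distillation of secret key and entanglement from quantum states,'' \emph{Proc. R. Soc. A}, vol.~461, pp.~207--235, 2005.

\bibitem{fang2025} K.~Fang, H.~Fawzi, and O.~Fawzi, ``Efficient approximation of regularized relative entropies and applications,'' arXiv:2502.15659, 2025.

\bibitem{ao2026} J.~Ao, A.~Philip, and A.~Streltsov, ``PPT entanglement with correlated catalysis: Monotones and irreversibility,'' arXiv:2608.20063, 2026.

\bibitem{lami2026} L.~Lami, ``On PPT entanglement distillation,'' arXiv:2610.12454, 2026.

\bibitem{zhu2026} C.~Zhu and X.~Wang, ``The min-Rains relative entropy is not tight for exact PPT entanglement distillation,'' arXiv:2608.12135, 2026.

\bibitem{lami2024} L.~Lami, F.~A. Mele, and B.~Regula, ``Computable entanglement cost under positive partial transpose operations,'' arXiv:2405.09613, 2024.

\bibitem{mele2026} F.~A. Mele, S.~Sen, and L.~Lami, ``Cost of entanglement simplified: a single-letter formula (after all),'' arXiv:2611.41528, 2026.

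\bibitem{lieb1976} E.~H. Lieb, ``Inequalities for some operator and matrix functions,'' \emph{Adv. Math.}, vol.~20, pp.~174--178, 1976.

\bibitem{catlin1999} D.~W. Catlin and J.~P. D'Angelo, ``An isometric imbedding theorem for holomorphic bundles,'' \emph{Math. Res. Lett.}, vol.~6, pp.~43--60, 1999.

\bibitem{bergweiler2015} W.~Bergweiler and A.~Eremenko, ``Distribution of zeros of polynomials with positive coefficients,'' \emph{Ann. Acad. Sci. Fenn. Math.}, vol.~40, pp.~375--383, 2015.

\bibitem{christandl2009} M.~Christandl, R.~K\"onig, and R.~Renner, ``Postselection technique for quantum channels with applications to quantum cryptography,'' \emph{Phys. Rev. Lett.}, vol.~102, 020504, 2009.

\bibitem{richberg1968} R.~Richberg, ``Stetige streng pseudokonvexe Funktionen,'' \emph{Math. Ann.}, vol.~175, pp.~257--286, 1968.

\bibitem{hormander1968} L.~H\"ormander and J.~Wermer, ``Uniform approximation on compact sets in $\mathbb C^n$,'' \emph{Math. Scand.}, vol.~23, pp.~5--21, 1968.

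\bibitem{bost2004} J.-B. Bost, ``Germs of analytic varieties in algebraic varieties: canonical metrics and arithmetic algebraization theorems,'' in \emph{Geometric Aspects of Dwork Theory}. de Gruyter, 2004.

\bibitem{lami2025} L.~Lami, ``A solution of the generalized quantum Stein's lemma,'' \emph{IEEE Trans. Inf. Theory}, vol.~71, 2025.

\bibitem{grinko2026} D.~Grinko and L.~Lami, ``Sample complexity of quantum resource testing via one-shot quantum blurring,'' arXiv:2607.24712, 2026.

\bibitem{klimek1991} M.~Klimek, \emph{Pluripotential Theory}. Oxford University Press, 1991.

\bibitem{hormander1990} L.~H\"ormander, \emph{An Introduction to Complex Analysis in Several Variables}, 3rd~ed. North-Holland, 1990.

\bibitem{gunning1965} R.~C. Gunning and H.~Rossi, \emph{Analytic Functions of Several Complex Variables}. Prentice-Hall, 1965.

\end{thebibliography}

\end{document}
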